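# Optimal rate in the central limit theorem for strongly ergodic Markov chains and strongly mixing sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under a functional hypothesis $(\mathcal H)$ on a Markov kernel and its Fourier kernels, Hervé obtained the rate $O(n^{-\tau/2})$, for every $\tau<1$, in the central limit theorem for $\sum_{k\le n}\xi(X_k)$. We prove that $(\mathcal H)$ gives $O(n^{-1/2})$. We then replace the assumptions on the Fourier kernels by the strong mixing condition $\alpha(k)=O(k^{-2})$, and we show that with neither assumption the best exponent is $1/4$. The mixing argument does not use the Markov property. It gives the rate $O(n^{-\delta/2})$, $0<\delta\le1$, for every centered stationary sequence with positive asymptotic variance such that $\sum_k k^\delta\int_0^{\alpha(k)}q^{2+\delta}<\infty$, where $q$ is the quantile function of the absolute value of a summand. In particular, the Berry–Esseen theorem holds for bounded sequences with $\sum_k k\alpha(k)<\infty$.

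## 1. Introduction

Let $Q$ be a transition kernel on $(E,\mathcal E)$ with invariant probability $\nu$, let $(X_n)$ be a chain with kernel $Q$ and initial law $\mu_0$, and let $\xi$ be a real function with $\nu(\xi)=0$. Put $\xi_k=\xi(X_k)$ and $S_n=\xi_1+\dots+\xi_n$. With $\sigma^2>0$ the asymptotic variance and $\Phi$ the standard normal distribution function, we study
$$\Delta_n=\sup_{x\in\mathbb R}\big|\mathbb P(S_n\le x\sigma\sqrt n)-\Phi(x)\big|.$$

Hervé [5] estimated $\Delta_n$ by combining Nagaev's spectral method, the perturbation theorem of Keller and Liverani [11], and a martingale estimate inspired by Jan [8]. His hypothesis $(\mathcal H)$ gave $O(n^{-\tau/2})$ for all $\tau<1$. The rate $n^{-1/2}$ required a stronger hypothesis involving a second Banach space, and it is this version that Hervé and Pène [6] later used.

We first show that the second space is unnecessary. We then ask whether the Fourier kernels need to be controlled at all. The conditions on them cannot simply be deleted, but they can be traded for polynomial strong mixing of $(\xi_k)$. This is the main part of the paper, and it applies to general stationary sequences.

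For example, let $(\xi_k)$ be stationary, centered and bounded, with $\sum k\alpha(k)<\infty$ and $\sigma>0$. Then $\Delta_n=O(n^{-1/2})$ by Corollary 3.1. To our knowledge this was open even for exponentially decreasing $\alpha(k)$; see [12].

The results are stated in Section 2, applied and tested for sharpness in Section 3, and proved in Section 4.

**Notation.** *The Fourier kernels are $Q(t)(x,dy)=e^{it\xi(y)}Q(x,dy)$, and $\varphi_n(t)=\mathbb E e^{itS_n}$. Stationary sequences are indexed by $\mathbb Z$. We write $S(j,k)=\sum_{j<i\le k}\xi_i$, which is $0$ if $j\ge k$, and*
$$\mathcal F_j=\sigma(\xi_i,\ i\le j),\qquad \mathcal G_j=\sigma(\xi_i,\ i>j),$$
$$\alpha(k)=\sup\{|\mathbb P(A\cap B)-\mathbb P(A)\mathbb P(B)|:A\in\mathcal F_0,\ B\in\mathcal G_{k-1}\}.$$
*The positive constants $c,C$ may change from line to line. They do not depend on lengths of sums or on frequencies.*

## 2. Hypotheses and statement of the results

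Let $\mathcal B$ be a Banach space of measurable functions that contains $\mathbf 1$ and embeds continuously in $\mathbb L^1(\nu)$. The kernel $Q$ is called $\mathcal B$-geometrically ergodic if it is bounded on $\mathcal B$ and $\|Q^nf-\nu(f)\mathbf 1\|\le C\kappa_0^n\|f\|$ for some $\kappa_0<1$. If also $\xi\in\mathcal B\subset\mathbb L^3(\nu)$, set
$$\check\xi=\sum_{n\ge0}Q^n\xi,\qquad \sigma^2=\nu(\check\xi^2)-\nu((Q\check\xi)^2),\qquad \psi=Q(\check\xi^2)-(Q\check\xi)^2-\sigma^2 .$$

**Hypothesis $(\mathcal H)$** (from [5]). *We have $\xi\in\mathcal B\subset\mathbb L^3(\nu)$, and:*

- (H1) *$Q$ is $\mathcal B$-geometrically ergodic.*
- (H2) *$\sum_{k\ge0}\|Q^k\psi\|_{\mathbb L^{3/2}(\nu)}<\infty$.*
- (H3) *$\nu(|e^{it\xi}-1||f|)\le C|t|\,\|f\|$ for $f\in\mathcal B$ and small $t$.*
- (H4) *For some $\kappa<1$ and all small $t$, $Q(t)$ is bounded on $\mathcal B$, has essential spectral radius at most $\kappa$, and satisfies $\|Q(t)^nf\|\le C\kappa^n\|f\|+C\nu(|f|)$.*

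**Theorem 2.1.** *Assume $(\mathcal H)$ and $\sigma>0$. If $\mu_0=\nu$, then $\Delta_n=O(n^{-1/2})$. The same holds for any initial law $\mu_0\in\mathcal B'$ such that*
$$\sup_n|(\mu_0-\nu)(Q(t)^n\mathbf 1)|=O(|t|)\quad\text{as }t\to0.\tag{2.1}$$

In the next hypothesis, $0<\delta\le1$ and no Markov structure is assumed.

**Hypothesis $(\mathcal M_\delta)$.** *The sequence $(\xi_k)$ is strictly stationary and centered, $\sigma>0$, and:*

- (M1) *$\mathbb ES_n^2=O(n)$ and $\alpha(k)=O(k^{-1-\delta})$.*
- (M2) *For each $K>0$ there is $C_K$ such that $|\varphi_n(t)-e^{-n\sigma^2t^2/2}|\le C_K|t|^\delta$ whenever $nt^2\le K$.*

**Theorem 2.2.** *Under $(\mathcal M_\delta)$, $\Delta_n=O(n^{-\delta/2})$. In particular, for $\mu_0=\nu$, Theorem 2.1 remains true when* (H3) *and* (H4) *are replaced by $\alpha(k)=O(k^{-2})$.*

***Remarks.***

1. We use two results of [5]. First, let $\xi\in\mathcal B\subset\mathbb L^3(\nu)$, $\mu_0=\nu$ and $\sigma>0$, and assume (H1), (H2). Then [5, Corollary 4.1] gives
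$$|\varphi_n(t)-e^{-n\sigma^2t^2/2}|\le C|t|\qquad(n\ge1,\ t\in\mathbb R),\tag{2.2}$$
the case $|t|>1/\sigma$ being trivial. Moreover $S_n$ is a martingale with stationary square-integrable increments plus a term bounded in $\mathbb L^2$, so $\mathbb ES_n^2=O(n)$. Thus the second assertion of Theorem 2.2 follows from the first.

2. Second, under (H1), (H3), (H4), the Keller–Liverani theorem gives $\rho<1$, numbers $\lambda(t)$ and rank-one projections $\Pi(t)$ such that $\|Q(t)^n-\lambda(t)^n\Pi(t)\|\le C\rho^n$ uniformly for small $t$ (see [11], [5, Theorem 4.1], [6, Section 4]). Since $\varphi_n(t)=\mu_0(Q(t)^n\mathbf 1)$, for $\mu_0\in\mathcal B'$ we obtain
$$\varphi_n(t)=c(t)\lambda(t)^n+O(\rho^n).\tag{2.3}$$
We shall need no regularity of $c(\cdot)$ or $\lambda(\cdot)$.

3. Theorem 2.1 contains both theorems of [5]. The second of these assumes in addition that $Q$ is geometrically ergodic on a space $\widetilde{\mathcal B}\supset\mathcal B$, that $\|Q(t)-Q\|_{\mathcal B\to\widetilde{\mathcal B}}=O(|t|)$, and that $\mu_0\in\mathcal B'\cap\widetilde{\mathcal B}'$. Then (2.1) follows from (H4) by applying $\mu_0-\nu$ to
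$$Q(t)^n\mathbf 1-\mathbf 1=\sum_{0\le j<n}Q^j(Q(t)-Q)Q(t)^{n-1-j}\mathbf 1 .$$

4. The coefficients $\alpha(k)$ are those of $(\xi_k)$, so the chain itself need not be mixing or irreducible. Stationarity is essential to our proof of Theorem 2.2.

## 3. Examples

### 3.1. Application to strongly mixing sequences

For a random variable $Y$, let $q_Y(u)=\inf\{x\ge0:\mathbb P(|Y|>x)\le u\}$, and write $q=q_{\xi_0}$.

**Corollary 3.1.** *Let $0<\delta\le1$, and let $(\xi_k)$ be strictly stationary and centered, with $\mathbb E|\xi_0|^{2+\delta}<\infty$ and*
$$\sum_{k\ge1}k^\delta\int_0^{\alpha(k)}q(u)^{2+\delta}\,du<\infty.\tag{3.1}$$
*Then $\sigma^2=\sum_{k\in\mathbb Z}\operatorname{Cov}(\xi_0,\xi_k)$ converges absolutely. If $\sigma>0$, then $\Delta_n=O(n^{-\delta/2})$.*

Condition (3.1) holds in each of the following cases:

- $\xi_0$ is bounded and $\sum k^\delta\alpha(k)<\infty$;
- $\xi_0\in\mathbb L^r$ with $r>2+\delta$, and $\sum k^\delta\alpha(k)^{1-(2+\delta)/r}<\infty$;
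- $\alpha(k)$ decreases exponentially and $\mathbb E\big[|\xi_0|^{2+\delta}\log^{1+\delta}(2+|\xi_0|)\big]<\infty$.

For $\delta=1$, (3.1) is the condition under which Dedecker and Rio [4] obtained the rate $n^{-1/2}$ in the Wasserstein distance $W_1$. In Kolmogorov distance, Bolthausen [1] proved this rate for Harris chains when $\xi_0\in\mathbb L^r$ and $\sum k^{(r+3)/(r-3)}\alpha(k)<\infty$, a condition that implies (3.1). Rio [14] proved it for bounded sequences with $\sum k\phi(k)<\infty$, where $\phi(k)\ge\alpha(k)$ are the uniform mixing coefficients. Corollary 3.1 extends both results in the stationary case.

For general strongly mixing sequences, Tikhomirov [15] obtained $n^{-1/2}\log^2n$ under exponential mixing and a third moment. Under polynomial mixing conditions, the quadratic transport bounds of [3] lead to $n^{-1/3}$. Jirak's optimal rates [9, 10] concern functions of independent innovations under coupling conditions, which are not comparable with strong mixing.

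**Proof of Corollary 3.1.** The Appendix shows that (3.1) gives absolute convergence and, if $\sigma>0$, Hypothesis $(\mathcal M_\delta)$. Apply Theorem 2.2. $\square$

The next statement shows that the mixing exponent and, for $\delta=1$, the logarithmic moment above cannot be lowered.

**Proposition 3.1.** *Let $0<\delta\le1$ and $0<\beta<2$. Each of the following is realized by a centered stationary sequence with $\sigma>0$.*

(i) *All moments are finite and $\alpha(k)=O(k^{-1-\delta})$. For large $n$, $\Delta_n\ge cn^{-\delta/2}$ if $\delta<1$, and $\Delta_n\ge cn^{-1/2}\log n$ if $\delta=1$.*

(ii) *$\alpha(k)$ decreases exponentially and $\mathbb E[|\xi_0|^3\log^{\beta'}(2+|\xi_0|)]<\infty$ for all $\beta'<\beta$. For large $n$, $\Delta_n\ge cn^{-1/2}(\log n)^{2-\beta}$.*

**Proof.** Let $P_{j,l}$ ($j\in\mathbb Z$, $l\ge1$) be independent Poisson variables with means $w_l$, and put
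$$\xi_k=\sum_{(j,l):\ j<k\le j+l}h_l(P_{j,l}-w_l).$$
For (i) take $w_l=l^{-3-\delta}$ and $h_l=1$. For (ii) take $w_l=e^{-l}$ and $h_l=\max\{1,(e^ll^{-2-\beta})^{1/3}\}$.

The variable $\xi_0$ is centered compound Poisson, with Lévy measure giving mass $lw_l$ to $h_l$. This yields the moment assertions. Setting $P_{j,l}=0$ for the intervals $(j,j+l]$ that contain both $0$ and $k$ makes past and future independent, so $\alpha(k)\le C\sum_{l>k}lw_l$. Also $\sigma^2=\sum w_l(lh_l)^2$, and $\sum w_l(lh_l)^s<\infty$ for some $s\in(2,3)$.

Let $x_{j,l}=h_l\,\#\big((j,j+l]\cap(0,n]\big)$. Then $x_{j,l}\le lh_l$, $\sum_jx_{j,l}=nlh_l$, and
$$\varphi_n(t)=\exp\sum_{j,l}w_l(e^{itx_{j,l}}-1-itx_{j,l}).$$
For $1\le t\sqrt n\le2$ we therefore have $\varphi_n(t)=|\varphi_n(t)|e^{-i\vartheta}$, with $|\varphi_n(t)|\ge e^{-2\sigma^2}$ and $\vartheta=\sum w_l(tx_{j,l}-\sin tx_{j,l})$. All terms of $\vartheta$ are nonnegative, and
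$$cn^{-1/2}\sum_{l:\ lh_l\le\sqrt n}w_l(lh_l)^3\le\vartheta\le Cn^{1-s/2}.$$

Take $f(x)=\int\chi(u)\sin(ux)\,du$, with $\chi\ge0$ smooth, nonzero and supported in $[1,2]$. This is an odd Schwartz function, so $|\mathbb Ef(S_n/\sqrt n)|\le\|f'\|_1\Delta_n$. Hence, for large $n$, $\Delta_n$ is at least a constant times the lower bound for $\vartheta$. Evaluating that sum proves (i) and (ii). $\square$

### 3.2. Chains satisfying only (H1)–(H3)

Inequality (2.2) and Esseen's inequality (4.1) below, with $t_1=n^{-1/4}$, give $\Delta_n=O(n^{-1/4})$. For martingales this is Jan's bound [8]. The exponent cannot be improved.

**Proposition 3.2.** *For any positive sequence $\eta_n\to0$, there is a stationary chain with $\xi\in\mathcal B\subset\mathbb L^3(\nu)$ and $\sigma=1$, satisfying* (H1)–(H3)*, such that $\Delta_n\ge c\,\eta_nn^{-1/4}$ for infinitely many $n$.*

Bolthausen [2] met the exponent $1/4$ for nonstationary martingales. A coboundary that detects the position of a Gaussian walk, as below, is used for another purpose in [10, Proposition 3.5].

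**Proof.** We may assume $\eta_n\ge n^{-1/8}$. Let $\varepsilon_k$ be standard normal variables and $\zeta_k$ symmetric signs, all independent. The chain is $X_k=(\varepsilon_{k-i},\zeta_{k-i})_{i\ge0}$. For integers $n_j$ to be chosen, set
$$L_j=\eta_{n_j}n_j^{1/4},\qquad A_{j,k}=\{|\varepsilon_{k-n_j+1}+\dots+\varepsilon_k|\le L_j\},\qquad p_j=\mathbb P(A_{j,0}).$$
Then $p_j\sim\sqrt{2/\pi}\,L_j/\sqrt{n_j}$ and $L_j^3p_j\le\eta_{n_j}^4$. Let $n_j$ grow so fast that
$$\sum_jL_jp_j^{1/3}<\infty,\qquad\sum_{i<j}L_i<L_j/8,\qquad\sum_{i>j}p_i=o(p_j).$$
Define, on an absorbing set of full measure,
$$g(X_k)=2\zeta_k\sum_jL_j1_{A_{j,k}},\qquad \xi(X_k)=\varepsilon_k+g(X_k)-g(X_{k-1}).$$
Then $g\in\mathbb L^3(\nu)$, $Qg=0$ and $Q\xi=-g$. So (H1) holds on $\mathcal B=\operatorname{span}(\mathbf 1,g,\xi)$, with $\sigma=1$ and $\psi=0$. Condition (H3) follows from the Cauchy–Schwarz inequality.

Let $n=n_j$ and $W=\varepsilon_1+\dots+\varepsilon_n$. Outside an event of probability $o(p_j)$,
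$$\big|S_n-W-2\zeta_nL_j1_{\{|W|\le L_j\}}+2\zeta_0L_j1_{A_{j,0}}\big|<L_j/2 .$$
Since $|W+2\zeta_nL_j1_{\{|W|\le L_j\}}|\ge L_j$, the inequality $|S_n|\le L_j/2$ then forces both $A_{j,0}$ and $|W|\le5L_j$. These two events are independent, so their intersection has probability $O(p_j^2)$. Thus $\mathbb P(|S_n|\le L_j/2)=o(p_j)$, whereas the corresponding Gaussian probability is equivalent to $p_j/2$. $\square$

## 4. Proof of Theorems 2.1 and 2.2

We normalize $\sigma=1$. Esseen's inequality states that, for $t_1>0$,
$$\Delta_n\le C\int_0^{t_1}|\varphi_n(t)-e^{-nt^2/2}|\,\frac{dt}t+\frac C{t_1\sqrt n}.\tag{4.1}$$

### 4.1. Proof of Theorem 2.1

By (2.1), the estimate (2.2) holds under $\mu_0$ for small $t$. Let $0<t\le t_1$ with $t_1$ small, and put $\ell=\lceil t^{-2}\rceil$ and $f_k=c(t)\lambda(t)^k$.

For $\ell\le k\le2\ell$ we have $e^{-kt^2/2}\ge e^{-2}$ and $\rho^k=O(t)$. So (2.2) and (2.3) give $f_k=e^{-kt^2/2}(1+O(t))$. Taking a quotient eliminates $c(t)$:
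$$\lambda(t)^\ell=f_{2\ell}/f_\ell=e^{-\ell t^2/2}(1+O(t)).$$

If $t\ge n^{-1/2}$, then $n\ge\ell$. Write $n=k+(r-1)\ell$ with $\ell\le k<2\ell$, so that $r\le nt^2$. Since $f_n=f_k(\lambda(t)^\ell)^{r-1}$,
$$|f_n-e^{-nt^2/2}|\le e^{-nt^2/2}(e^{Crt}-1)\le Cte^{-nt^2/4}.$$
Use this and (2.3) on $[n^{-1/2},t_1]$, and use (2.2) on $(0,n^{-1/2})$. The integral in (4.1) is then $O(n^{-1/2}+\rho^n\log n)$. $\square$

### 4.2. An inequality at low frequencies

From now on we assume $(\mathcal M_\delta)$ and put $a=1+\delta\in(1,2]$.

We use the classical covariance inequality [7]. If $U_1,\dots,U_r$ are bounded complex variables depending on successive intervals of indices at distance at least $m$ from one another, then
$$\Big|\mathbb E\prod U_i-\prod\mathbb EU_i\Big|\le16\,r\,\alpha(m)\prod\|U_i\|_\infty.\tag{4.2}$$

The proof has two parts. Sections 4.2 and 4.3 create gaps in the sum and expand in the omitted factors, in the tradition of Stein and Tikhomirov [15]. The resulting bound does not tend to zero with $n$ at a fixed frequency. Sections 4.4 and 4.5 overcome this by averaging over translates of the summation window, in the manner of van der Corput.

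**Lemma 4.1.** *For small $t\ne0$ and all $n\ge1$,*
$$|\varphi_n(t)-e^{-nt^2/2}|\le C|t|^\delta e^{-nt^2/4}+C(nt^2)^2|t|^{\delta+1/3}.$$

**Proof.** By (M2) we may assume $nt^2\ge4$. Put $\ell=\lceil t^{-2}\rceil$, $m=\lceil|t|^{-2/3}\rceil$ and $\eta=|t|^{\delta+1/3}$. Then $mt^2+\alpha(m)\le C\eta$.

Divide $(0,n]$ into $r=\lfloor n/\ell\rfloor\le nt^2$ intervals of lengths $\ell_j\in[\ell,2\ell)$. Write the contribution of the $j$th interval to $e^{itS_n}$ as $B_j(1+D_j)$, where $1+D_j$ comes from its last $m$ indices. Then $\mathbb E|D_j|^2\le Cmt^2\le C\eta$. Since $|1+D_j|=1$,
$$\Big|\prod_j(1+D_j)-1-\sum_jD_j\Big|\le\sum_{i<j}|D_i||D_j|.$$
Set $B_{r+1}=1$ and $b_j=\mathbb EB_j$. By (4.2),
$$\varphi_n(t)=\prod_jb_j+\sum_{j=1}^r\mathbb E[B_jD_jB_{j+1}]\prod_{i\ne j,j+1}b_i+O(r^2\eta).$$

By (M2), $b_j=e^{-\ell_jt^2/2}(1+O(|t|^\delta))$ for $j\le r$. In particular $|b_j|\ge c$. For $j<r$, (4.2) and (M2) give
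$$\mathbb E[B_jD_jB_{j+1}]=\varphi_{\ell_j+\ell_{j+1}-m}(t)-b_jb_{j+1}+O(\eta)=O(|t|^\delta).$$
Likewise $\mathbb E[B_rD_r]=\varphi_{\ell_r}(t)-b_r=O(|t|^\delta)$. Therefore
$$|\varphi_n(t)-e^{-nt^2/2}|\le e^{-nt^2/2}(e^{Cr|t|^\delta}-1)+Cr^2\eta,$$
which proves the lemma when $t$ is small. $\square$

### 4.3. A factorization estimate

Define
$$\gamma_n(t)=\sup|\mathbb E[Fe^{itS_n}G]|,$$
where $F$ is $\mathcal F_0$-measurable, $G$ is $\mathcal G_n$-measurable, and $|F|,|G|\le1$. This quantity is even in $t$, nonincreasing in $n$, and at least $|\varphi_n(t)|$.

**Lemma 4.2.** *For small $t\ne0$ and all $n\ge0$, $\gamma_n(t)\le Ce^{-nt^2/4}+C|t|^{1/6}$.*

**Proof.** The bound is trivial for $nt^2<1$. By monotonicity it suffices to treat $1\le nt^2\le|t|^{-1/12}$. Let $m=\lceil|t|^{-2/3}\rceil$. Deleting the first and last $m$ terms of $S_n$ changes the expectation by at most $C|t|\sqrt m$. By (4.2),
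$$\gamma_n(t)\le|\varphi_{n-2m}(t)|+C|t|\sqrt m+C\alpha(m)\le|\varphi_{n-2m}(t)|+C|t|^{2/3}.$$
Apply Lemma 4.1. $\square$

The next lemma creates a gap of length comparable to $d^{-2}$. Averaging over the position of the gap avoids any loss in the exponent of $d$.

**Lemma 4.3.** *Fix $\epsilon>0$. Let $|v|\le d\le1$, $n\ge d^{-2-\epsilon}$, $h\ge0$ and $t,s\in\mathbb R$. If $F$ is $\mathcal F_{-h}$-measurable, $G$ is $\mathcal G_{n+h}$-measurable, and $|F|,|G|\le1$, then*
$$\big|\mathbb E\big[Fe^{itS(-h,0)}e^{ivS_n}e^{isS(n,n+h)}G\big]\big|\le C_\epsilon\big(\gamma_h(t)\gamma_h(s)+d^{2a}\big).$$

**Proof.** We may assume that $d$ is small. Take $m=\lfloor c_0d^{-2}\rfloor$. Since $|\varphi_m(v)-1|\le d\|S_m\|_2$, a small $c_0$ ensures $|\varphi_m(v)|\ge1/2$. Put $r=\lceil8/\epsilon\rceil$ and $R=\lfloor n/(rm)\rfloor-1\ge cd^{-\epsilon}$.

Inside $(0,n]$ choose $r$ successive groups, each made of $R$ consecutive intervals of length $m$. Leave $m$ indices between groups. Set
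$$Y_j=1-\frac1{R\,\varphi_m(-v)}\sum_{(u,u+m]\text{ in group }j}e^{-ivS(u,u+m)}.$$
Then $|Y_j|\le3$ and $\mathbb EY_j=0$. By (4.2) and $\sum\alpha(k)<\infty$, we have $\mathbb E|Y_j|^2\le C/R$.

Insert into the expectation the identity
$$1=Y_1\cdots Y_r+\sum_{j=1}^rY_1\cdots Y_{j-1}(1-Y_j).$$
The first term contributes at most $\mathbb E\prod|Y_j|\le C_\epsilon(R^{-r/2}+\alpha(m))\le C_\epsilon d^{2a}$.

The $j$th term of the sum contributes $1/\varphi_m(-v)$ times an average over $u$ of $\mathbb E[UV]$, where
$$U=Fe^{itS(-h,0)}\,Y_1\cdots Y_{j-1}\,e^{ivS(0,u)},\qquad V=e^{ivS(u+m,n)}\,e^{isS(n,n+h)}G .$$
These variables are separated by $m$ indices. By the definition of $\gamma_h$ and stationarity, $|\mathbb EU|\le3^r\gamma_h(t)$ and $|\mathbb EV|\le\gamma_h(s)$. Conclude with (4.2) and $\alpha(m)\le Cd^{2a}$. $\square$

**Lemma 4.4.** *For each $\epsilon>0$, we have $\gamma_n(t)\le C_\epsilon|t|^{2a}$ whenever $n\ge|t|^{-2-\epsilon}$.*

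**Proof.** We may assume that $t$ is small. Let $h=\lceil|t|^{-2-\epsilon/2}\rceil$. Lemma 4.2 gives $\gamma_h(t)\le C_\epsilon|t|^{1/6}$. Lemma 4.3 gives
$$\gamma_{3k}(t)\le C_\epsilon(\gamma_k(t)^2+|t|^{2a})\qquad(k\ge h).$$
Five iterations yield $\gamma_{243h}(t)\le C_\epsilon|t|^{2a}$, because $32/6>2a$. For small $t$ we have $243h\le n$. $\square$

### 4.4. A mean square estimate

**Lemma 4.5.** *For each $\epsilon>0$ there are $t_\epsilon>0$ and $C_\epsilon$ such that, if $0<|t|\le t_\epsilon$ and $N$ is a power of $2$,*
$$\frac1{N^2}\sum_{k,l=1}^N|\varphi_{|k-l|}(t)|^2\le C_\epsilon N^\epsilon\Big(\frac1{Nt^2}+N^{-a/2}\Big).$$

**Proof.** Let $(\xi'_k)$ be an independent copy of $(\xi_k)$, and let $\tilde S$ denote the sums of $\xi_k-\xi_k'$. Conditioning on $\xi'$ shows that the analogue of $\gamma_M(t)$ for this sequence is at most $\gamma_M(t)$. Conditioning on $\xi'$ and applying (4.2) first to $\xi$, then to $\xi'$, shows that (4.2) holds for it with $r=2$ and a larger constant.

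Choose $p\in(2,3]$ with $a/p\ge a/2-\epsilon$, and put $\omega=1-a/(2p)>1/2$. Choose $\tau$ with $1/2<\tau<\min\{\omega,(1+\epsilon)/2\}$, and then $\kappa\in(0,1)$ with $\sqrt2+5\kappa\le2^\tau$. Set
$$Z_N=\sum_{k=1}^Ne^{it\tilde S_k},\qquad x_N=\|Z_N\|_2,\qquad y_N=\|Z_N\|_p .$$
The quantity to be bounded is $x_N^2/N^2$.

For $m\ge1$ let $Z'=\sum_{N+m<k\le2N+m}e^{it\tilde S_k}$. Then $|Z_{2N}-Z_N-Z'|\le2m$. Moreover $Z'=e^{it\tilde S_{N+m}}G$, where $G$ has the law of $Z_N$ and depends only on indices greater than $N+m$. We make two choices of $m$.

*First choice: $m=M=\lceil K/t^2\rceil$.* We have $\overline{Z_N}Z'=Fe^{it\tilde S(N,N+M)}G$, where $F=\overline{Z_N}e^{it\tilde S_N}$ depends only on indices at most $N$. Truncate $F$ and $G$ at the level $Ay_N$. The discarded parts have $\mathbb L^2$ norm at most $A^{1-p/2}y_N$. Hence
$$|\mathbb E\overline{Z_N}Z'|\le\big(A^2\gamma_M(t)+2A^{1-p/2}\big)y_N^2 .$$
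Fix $A$ large, and then $K$ large and $t_\epsilon$ small. By Lemma 4.2 the right side is then at most $\kappa^4y_N^2/2$. Therefore
$$x_{2N}\le\sqrt2\,x_N+\kappa^2y_N+2M.\tag{4.3}$$

*Second choice: $m=\lceil\sqrt N\rceil$.* For $u,v\ge0$ we have $(u+v)^p\le u^p+v^p+12(u^{p-1}v+uv^{p-1})$. Since $|Z_N|,|G|\le N$ and $p-1\le2$, mixing gives
$$\mathbb E[|Z_N|^{p-1}|G|]\le x_N^p+CN^{p-a/2},$$
and the same bound holds with the two variables exchanged. Thus $\mathbb E(|Z_N|+|G|)^p\le2y_N^p+24x_N^p+CN^{p-a/2}$, and
$$y_{2N}\le\sqrt2\,y_N+5x_N+CN^\omega.\tag{4.4}$$

By (4.3) and (4.4), $z_N=x_N+\kappa y_N$ satisfies
$$z_{2N}\le2^\tau z_N+2M+CN^\omega .$$
Start from the power of two $N_0\in[M,2M)$, for which $z_{N_0}\le4M$. Since $\tau<\omega$, iteration gives $z_N\le C_\epsilon(M^{1-\tau}N^\tau+N^\omega)$ for $N\ge N_0$. Consequently
$$x_N^2/N^2\le C_\epsilon(MN^{\epsilon-1}+N^{-a/p}),$$
which is the required bound. For $N<N_0$, use $x_N\le N$. $\square$

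### 4.5. Averaging over windows

Fix $\epsilon=1/200$ and put $u_n=n^{-1/2+\epsilon}$. Fix $t_1\in(0,1)$ so small that Lemmas 4.1, 4.2 and 4.5 apply for $0<|t|\le t_1$. From now on $n$ is large. In particular $n/4\ge u_n^{-2-\epsilon}$.

**Proposition 4.1.** *Let $J\subset[T,2T]\subset(0,t_1]$ be an interval of length $d\ge n^{-1/3}$, and let $I=d^{-1}\int_J|\varphi_n(t)|\,dt$. Then*
$$I^2\le Cd^{2a}+\frac{Cn^{2\epsilon}}{d\sqrt n}\Big(\frac1{nT^2}+n^{-a/2}\Big),\tag{4.5}$$
$$I^2\le Cd^{2a}+\frac C{d\sqrt n}\Big(\frac1{nT^2}+n^\epsilon T^{4a}\Big).\tag{4.6}$$

**Proof.** Let $N$ be the power of two in $(n/4,n/2]$. Put
$$W_k=S(k,k+n),\qquad V(t)=\frac1N\sum_{k=1}^Ne^{itW_k},\qquad \Gamma(t,s)=\mathbb E[V(t)\overline{V(s)}].$$
By stationarity, $\mathbb EV(t)=\varphi_n(t)$. Choose a measurable $\chi$ of modulus one with $\chi\varphi_n=|\varphi_n|$. The Cauchy–Schwarz inequality gives
$$I^2\le\mathbb E\Big|\frac1d\int_J\chi(t)V(t)\,dt\Big|^2\le\frac1{d^2}\iint_{J\times J}|\Gamma(t,s)|\,dt\,ds.$$

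The number $\Gamma(t,s)$ is the average over $1\le k,l\le N$ of $\Gamma_{kl}=\mathbb Ee^{i(tW_k-sW_l)}$. Let $h=|k-l|$. For $k\le l$,
$$tW_k-sW_l=tS(k,l)+(t-s)S(l,k+n)-sS(k+n,l+n),\tag{4.7}$$
and there is a symmetric formula for $k>l$. The outer intervals have length $h$. The middle one has length $n-h\ge N\ge d^{-5/2}$. By the definition of $\gamma_N$ and by Lemma 4.3,
$$|\Gamma_{kl}|\le\gamma_N(t-s),\qquad|\Gamma_{kl}|\le C\gamma_h(t)\gamma_h(s)+Cd^{2a}.\tag{4.8}$$
If $|t-s|\ge u_n$, the first bound and Lemma 4.4 give $|\Gamma(t,s)|\le Cd^{2a}$. Hence
$$I^2\le Cd^{2a}+\frac1d\sup_{t\in J}\int_{s\in J,\ |s-t|\le u_n}|\Gamma(t,s)|\,ds.\tag{4.9}$$

*Proof of (4.5).* When $s=t$, the middle term of (4.7) vanishes. So (4.2) gives $\Gamma_{kl}=|\varphi_h(t)|^2+O(\alpha(N))$. By Lemma 4.5,
$$\Gamma(t,t)\le Cn^\epsilon\big((nT^2)^{-1}+n^{-a/2}\big)\qquad(t\in J).$$
Insert $|\Gamma(t,s)|^2\le\Gamma(t,t)\Gamma(s,s)$ into (4.9).

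*Proof of (4.6).* For $h\ge T^{-13/6}$, the second bound in (4.8) and Lemma 4.4 give $|\Gamma_{kl}|\le CT^{4a}+Cd^{2a}$. For $h<T^{-13/6}$, combine the two bounds in (4.8) through $\min(x+z,y)\le\sqrt{xy}+z$. With Lemma 4.2 this gives
$$|\Gamma_{kl}|\le C\big(e^{-hT^2/4}+T^{1/6}\big)\gamma_N(t-s)^{1/2}+Cd^{2a}.$$
Each value of $h$ arises from at most $2N$ pairs $(k,l)$. Therefore
$$|\Gamma(t,s)|\le Cd^{2a}+CT^{4a}+\frac C{nT^2}\,\gamma_N(t-s)^{1/2}.$$
Finally, by Lemma 4.2,
$$\int_{|v|\le u_n}\gamma_N(v)^{1/2}\,dv\le C(n^{-1/2}+u_n^{13/12})\le Cn^{-1/2}.$$
Substitution in (4.9) proves (4.6). $\square$

### 4.6. Proof of Theorem 2.2

Put $T_n=n^{-\delta/(4a)}$. Then $T_n\ge n^{-1/8}$ and $T_n^{2a}=n^{-\delta/2}$. We split the integral in (4.1) into three ranges.

*The range $0<t\le u_n$.* By Lemma 4.1 its contribution is at most
$$Cn^{-\delta/2}+Cn^2u_n^{13/3+\delta}\le Cn^{-\delta/2},$$
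because $\epsilon(13/3+\delta)<1/6$. For $t\ge u_n$ the Gaussian term contributes less than any negative power of $n$, so it remains to integrate $|\varphi_n(t)|/t$.

*The range $u_n\le t\le2T_n$.* Lemma 4.4 gives $|\varphi_n(t)|\le Ct^{2a}$. The contribution is at most $CT_n^{2a}=Cn^{-\delta/2}$.

*The range $2T_n\le t\le t_1$.* Cover it by the intervals $[T,2T]$ with $T=2^{-j}t_1\ge T_n$ and $j\ge1$. For each such $T$ set
$$L=\min\{T/T_n,\ n^{1/50}\},\qquad d=T_n^2/L .$$
Then $n^{-1/3}\le d\le T$, and
$$d^{2a}\le\frac{n^{-\delta}}L,\qquad\frac1{d\sqrt n}\le Ln^{-1/4},\qquad\frac1{nT^2}\le\frac{n^{-3/4}}{L^2}.$$
At most $2T/d$ subintervals of length $d$ cover $[T,2T]$. So $\int_T^{2T}|\varphi_n(t)|\,dt/t$ is at most twice the largest of the corresponding averages $I$.

If $T/T_n\le n^{1/50}$, then $T^{4a}\le n^{-\delta}L^8$, and (4.6) gives
$$I^2\le Cn^{-\delta}L^{-1}\big(1+L^{10}n^{\epsilon-1/4}\big)\le Cn^{-\delta}\,T_n/T .$$
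Summing a geometric series, these intervals contribute $O(n^{-\delta/2})$.

If $T/T_n>n^{1/50}$, then (4.5) and $a/2\ge\delta$ give
$$I^2\le C\big(n^{-\delta-1/50}+n^{-1-1/100}+n^{3/100-1/4-a/2}\big)\le Cn^{-\delta-1/100}.$$
There are $O(\log n)$ such intervals, so they contribute $o(n^{-\delta/2})$.

Inequality (4.1) now gives $\Delta_n=O(n^{-\delta/2})$. $\square$

## Appendix. Proof of $(\mathcal M_\delta)$ under condition (3.1)

For $\delta=1$, (M2) also follows from [4, Theorem 3.1]. We give a direct argument of Lindeberg type for all $\delta$.

Put $p=2+\delta$ and $\theta(k)=\int_0^{\alpha(k)}q^p$, and assume that $\xi_0$ is not almost surely zero. Covariances of complex variables are taken without conjugation. Rio's inequality [13] states that, if $U$ is $\mathcal F_0$-measurable and $V$ is $\mathcal G_{k-1}$-measurable, then
$$|\operatorname{Cov}(U,V)|\le C\int_0^{\alpha(k)}q_Uq_V.\tag{A.1}$$

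Since $q$ is nonincreasing, $\theta(k)\ge\alpha(k)\mathbb E|\xi_0|^p$. So $\sum k^\delta\alpha(k)<\infty$, and monotonicity gives $\alpha(k)=O(k^{-1-\delta})$. By (A.1),
$$|\operatorname{Cov}(\xi_0,\xi_k)|\le C(\alpha(k)+\theta(k))\le C\theta(k).$$
This proves the absolute convergence of $\sigma^2$, and (M1).

The functional
$$[Y]_k=\Big(\int_0^{\alpha(k)}q_Y^p\Big)^{1/p}=\sup\big\{\mathbb E[|Y|^pZ]^{1/p}:0\le Z\le1,\ \mathbb EZ\le\alpha(k)\big\}$$
is a seminorm. It satisfies $[\xi_i]_k^p=\theta(k)$ and $\alpha(k)\mathbb E|Y|^p\le[Y]_k^p$. We also use $q_{UV}(u)\le q_U(u/2)q_V(u/2)$.

Let $e_j=e^{it\xi_j}-1$ and $\hat e_0=e_0-\mathbb Ee_0$. For $1\le j\le n$ and $l\in\{1,2,4,\dots\}$ put
$$G_{j,l}=e^{itS(j+l-1,n)}-e^{itS(j+2l-1,n)}.$$
Telescoping gives $e^{itS_n}=1+\sum_je_je^{itS(j,n)}$ and $e^{itS(j,n)}=1+\sum_lG_{j,l}$. By stationarity $\varphi_{n+1}=\mathbb E[(1+e_0)e^{itS_n}]$, and therefore
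$$\varphi_{n+1}=(1+\mathbb Ee_0)\varphi_n+\sum_{j=1}^n\operatorname{Cov}(e_0,e_j)\varphi_{n-j}+\sum_{j,l}\mathbb E\big[\hat e_0e_j(G_{j,l}-\mathbb EG_{j,l})\big].\tag{A.2}$$

Each term of the last sum is a covariance across the gap $j$, and also across the gap $l$. Moreover $|G_{j,l}|\le2|tY|^\delta$, where $Y$ is a sum of at most $l$ of the $\xi_i$. Apply (A.1) with $k=\max(j,l)$, then Hölder's inequality with exponents $p,p,p/\delta$. The term is at most
$$C|t|^\delta[\hat e_0]_k[e_j]_k[Y]_k^\delta\le C|t|^pl^\delta\theta(\max(j,l)).$$
Since $l$ is dyadic and $\theta$ is nonincreasing, these bounds sum to at most $C|t|^p\sum_kk^\delta\theta(k)$.

For the other terms of (A.2), Taylor's formula and (A.1), together with $|e_j-it\xi_j|\le2|t\xi_j|^{1+\delta}$, give
$$\mathbb Ee_0=-\tfrac12t^2\,\mathbb E\xi_0^2+O(|t|^p),\qquad\operatorname{Cov}(e_0,e_j)=-t^2\operatorname{Cov}(\xi_0,\xi_j)+O(|t|^p\theta(j)).$$
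We also have $|\varphi_{n-j}-\varphi_n|\le C|t|^\delta j^\delta$ and $\sum_{j>n}\theta(j)\le C(n+1)^{-\delta}$. Thus (A.2) becomes
$$\varphi_{n+1}(t)=\big(1-\tfrac12\sigma^2t^2\big)\varphi_n(t)+O\big(|t|^p+t^2(n+1)^{-\delta}\big)\qquad(n\ge0).$$

Suppose that $\sigma^2t^2\le2$ and $|t|\le1$. Summing this recursion, and using $|(1-x)^n-e^{-nx}|\le nx^2$ for $0\le x\le1$, we obtain
$$|\varphi_n(t)-e^{-n\sigma^2t^2/2}|\le C\big(n|t|^{2+\delta}+t^2n^{1-\delta/2}\big).$$
The right side is at most $C_K|t|^\delta$ when $nt^2\le K$. For the remaining values of $t$, (M2) is trivial. $\square$
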